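# A sphere theorem for entire Grauert tubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed Riemannian manifold has an entire Grauert tube if its adapted complex structure exists on the whole tangent bundle. We prove that the entire tube of a simply connected, sufficiently pinched manifold of any dimension is the affine quadric. We also show that the dual metric is then a quadratic form in the angular momenta, so that these metrics depend on finitely many parameters. The starting point is that the complexified geodesic flow of every entire tube is complete. This has two consequences which need no pinching: every entire tube is an Oka manifold, and its fundamental group has an abelian subgroup whose index is bounded in terms of the dimension.

## 1. Introduction

Let $(M,g)$ be a closed connected real analytic Riemannian manifold of dimension $n$. Its *Grauert tube* is *entire* if the adapted complex structure of Lempert–Szőke [LS] and Guillemin–Stenzel [GS] exists on all of $X=TM$. Write $u(v)=|v|$. Then $u^2$ is a strictly plurisubharmonic exhaustion of $X$, the function $u$ solves $(\partial\bar\partial u)^n=0$ off $M$, and $v\mapsto -v$ is an antiholomorphic involution. The tube of the round sphere is the affine quadric
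$$\mathcal Q=\{x\in\mathbf C^{n+1}\mid x_1^2+\dots+x_{n+1}^2=1\},\qquad \cosh 2u=\|x\|^2 .$$

Aguilar and Burns [AB], and independently Totaro [T], showed that an affine algebraic entire tube over $S^2$ is a quadric. Their arguments use the classification of algebraic surfaces. At the end of [AB] the authors raise the same problem for $S^3$, and ask why entire metrics are so rare. Our main result answers both questions, in every dimension, for pinched metrics.

**Theorem 1.** *For each $n\ge2$ there is $\varepsilon_n>0$ with the following property. Let $M^n$ be simply connected, with entire tube $X$ and sectional curvature in $[1,1+\varepsilon_n]$.*

(a) *There is a biholomorphism $\Phi\colon X\to\mathcal Q$ taking $M$ to $S^n$, the involution to complex conjugation, and the holomorphic functions of growth $e^{O(u)}$ to the regular functions.*

(b) *There is a quadratic form $R$ on $\Lambda^2\mathbf R^{n+1}$ such that $\Phi$ takes the dual metric of $g$ to*
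$$|p|^2=R(x\wedge p),\qquad x\in S^n,\ p\in T_x^*S^n .$$

*If $M$ is not simply connected, then $X$ is the quotient of $\mathcal Q$ by a finite subgroup of $O(n+1)$.*

Thus the pinched entire metrics lie in an explicit family of dimension $n(n+2)(n+1)^2/12$, and the antipodal map is an isometry of each of them. They need not be round. Small Cheeger deformations of the round metric are entire by Aguilar's quotient theorem [A]; these include Berger spheres, and Szőke's surfaces of revolution [Sz]. The closest earlier result in higher dimensions is due to Burns and Leung [BL], who treat spheres on which all geodesics are closed with a common period. Theorem 1 assumes neither periodicity nor symmetry.

We do not remove the pinching hypothesis, even for $S^3$, and our $\varepsilon_n$ is not explicit. The next two results hold for all entire tubes.

**Theorem 2.** *The geodesic flow of $M$ extends to a holomorphic action of $\mathbf C$ on the holomorphic cotangent bundle $T^*X$. The manifold $X$ is elliptic in the sense of Gromov, and hence is an Oka manifold.*

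**Theorem 3.** *There is a constant $J_n$ such that, whenever $M^n$ has an entire tube, $\pi_1(M)$ and every finite group of isometries of $M$ contain an abelian subgroup of index at most $J_n$.*

Entire metrics have non-negative sectional curvature [LS]. Theorem 3 therefore proves, in this class, the conjecture of Fukaya and Yamaguchi [FY] on fundamental groups of non-negatively curved manifolds.

To prove Theorem 1 we must find the coordinate functions of the quadric on $X$. Laplace eigenfunctions will not do. Contrary to Proposition 2.1 of [AB], the Riemannian volume form need not extend holomorphically to $X$; see [T], [So]. We show instead that a positive multiple $\rho\,\mathrm{vol}$ does extend, and we express the Hessian of $\log\rho$ in terms of the focal points along geodesics. Eigenfunctions of the Laplacian with weight $\rho$ extend to $X$, with a sharp bound on their growth. Under pinching, the first $n+1$ non-constant ones satisfy a quadratic relation and embed $X$.

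We do not assume that $X$ is affine. Song [So], building on [AB] and on Demailly's criterion [D], proved that the complement of a hypersurface in $X$ is affine. We use his idea of combining $L^2$ estimates with the determinant of the extended metric. We need a precise form of his result, and in §4 we derive it from Theorem 2.

## 2. Holomorphic extension of the dual metric

We recall some facts from [LS]; see also [AB, §4]. The complex structure of $X$ and the function $u^2$ are real analytic. We measure $(1,0)$-vectors by the Kähler metric $|\xi|^2=2\,\partial\bar\partial u^2(\xi,\bar\xi)$, with Kähler form $\omega$. For a unit vector $v\in SM$ with geodesic $\gamma$, the leaf
$$P_v(z)=s\,\dot\gamma(t),\qquad z=t+is,$$
is a holomorphic map $\mathbf C\to X$. In the coordinates $(v,s)\mapsto P_v(is)$, the measure $\omega^n$ is a constant multiple of $s^{n-1}ds\,dv$, where $dv$ is Liouville measure.

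Choose an orthonormal basis $e_1,\dots,e_n=v$ at $\gamma(0)$. Let $\xi_j,\eta_j$ be the Jacobi fields with
$$\xi_j(0)=\eta_j'(0)=e_j,\qquad \xi_j'(0)=\eta_j(0)=0 .$$
Their $(1,0)$-parts extend to holomorphic sections of $P_v^*T^{1,0}X$, denoted by the same letters. The $\xi_j$ form a frame except at the *focal times* $t_j$, which are the real zeros of $\det(\xi_1,\dots,\xi_n)$. We always count these with multiplicity.

Write $\eta_j=\sum_k h_{kj}\xi_k$. The matrix $h(z)$ is symmetric and meromorphic, with $h_{nn}=z$ and $h_{jn}=0$ for $j<n$. For $s>0$ the matrix $Y=\operatorname{Im}h$ is positive definite, and the Gram matrix of the $\xi_j$ is $sY^{-1}$. On the real axis their Gram matrix is $(h')^{-1}$. The Schwarz lemma, applied to the Cayley transform of $h$, gives
$$\|Y^{-1/2}h'\,Y^{-1/2}\|\le 1/s. \tag{2.1}$$

The following is essentially contained in [AB] and [So].

**Proposition 2.1.** *The dual metric of $g$ extends to a holomorphic section $G$ of $\mathrm{Sym}^2TX$, and $|G(\alpha,\beta)|\le|\alpha||\beta|$.*

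*Proof.* Define $G$ on $X\setminus M$ by
$$G=\sum h'_{jk}\,\xi_j\otimes\xi_k. \tag{2.2}$$
This is real analytic. It is holomorphic along each leaf and has the dual metric as its boundary value on the real axis. Hence it agrees near $M$ with the local holomorphic extension of the dual metric. By analytic continuation $\bar\partial G=0$ everywhere. The bound is (2.1). ∎

Put $\Gamma(f,f')=G(df,df')$ and $\delta=\det G\in H^0(X,K_X^{-2})$. Then $\delta$ is bounded, and it has no zeros on $M$, although it may have zeros elsewhere.

Let $p(z)$ be the last element of the frame dual to $\xi_1,\dots,\xi_n$. It extends holomorphically across the real axis, where it equals $g(\dot\gamma,\cdot)$. For $s>0$ we have
$$p=2i\,\partial u,\qquad |p|=1,\qquad G(p,p)=1,\qquad Gp=\xi_n=(P_v)_*\partial_z. \tag{2.3}$$

## 3. Proof of Theorem 2

Let $D$ be the Hamiltonian vector field of $\frac12G(p,p)$ on $T^*X$. The entire curves $z\mapsto(P_v(z),p(z))$ are trajectories of $D$, since this is true for real $z$. After rescaling, every point of the real bundle $T^*M$ therefore lies on an entire trajectory.

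The next argument is a standard use of Hartogs' lemma; compare [F1]. Embed the Stein manifold $T^*X$ as a closed submanifold of $\mathbf C^N$, and let $F$ be a coordinate function. The functions
$$\frac1k\log\frac{|D^kF|}{k!}$$
are plurisubharmonic. By the local existence theorem for holomorphic differential equations, they are locally uniformly bounded above. They tend to $-\infty$ on $T^*M$, which is not pluripolar.

The regularized upper limit of such a sequence agrees with the upper limit off a pluripolar set. It is therefore identically $-\infty$. By Hartogs' lemma, $\sum z^kD^kF/k!$ converges locally uniformly on $\mathbf C\times T^*X$. The resulting map takes values in $T^*X$ by the identity theorem. Thus $D$ has a complete flow $\varphi_z$.

Let $\pi\colon T^*X\to X$ be the projection, and put $\exp=\pi\circ\varphi_1$. For $x\in M$, identify $T_x^*X$ with $T_xM\otimes\mathbf C$. Then
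$$\exp_x(zv)=P_v(z),\qquad d(\exp_x)_{zv}(e_j)=\eta_j(z)/z. \tag{3.1}$$
The matrix $h(is)$ is invertible for $s>0$. So every $q\in X$ can be written as $\exp_x(\zeta_q)$ with $x\in M$ and $d(\exp_x)$ invertible at $\zeta_q$.

For a holomorphic $1$-form $\theta$ on $X$, define
$$\sigma_\theta(y,w)=\exp\big(\varphi_{-1}(\theta(y))+w\big),\qquad w\in T^*_{\pi\varphi_{-1}(\theta(y))}X .$$
Since $\sigma_\theta(y,0)=y$, this is a spray. If $\theta(q)=\varphi_1(\zeta_q)$, its vertical differential at $q$ is $d(\exp_x)_{\zeta_q}$, so the spray is dominating at $q$.

As $X$ is Stein, $\theta$ can be prescribed on any discrete set. The locus where a spray fails to dominate is analytic. Choose a point on each irreducible component of this locus, and take a second spray dominating at those points. After $n+1$ steps we have finitely many sprays, one of which dominates at any given point. So $X$ is subelliptic. A subelliptic Stein manifold is elliptic and Oka [F2, §5.6]. ∎

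Completeness also gives a version of the Cartan–Hadamard covering lemma.

**Proposition 3.1.** *Let $Z\subset\mathbf C^N$ be a connected locally closed submanifold with a nondegenerate holomorphic dual metric $G_Z$. Let $\Phi\colon X\to\mathbf C^N$ be holomorphic, with $X'=\Phi^{-1}(Z)$ open and nonempty. If $\Phi\colon X'\to Z$ is a local biholomorphism taking $G$ to $G_Z$, then it is a surjective covering map.*

*Proof.* Let $c\colon[0,1]\to Z$ be a geodesic, and let $\Phi(q)=c(0)$. The geodesic $\tilde c$ in $X$ with the lifted initial data exists on $[0,1]$. The real analytic curves $\Phi\circ\tilde c$ and $c$ in $\mathbf C^N$ agree near $0$, and hence everywhere. So geodesics lift.

Given $y\in Z$, choose a ball $B\subset T_y^*Z$ which $\exp_y$ embeds in $Z$. Each $q\in\Phi^{-1}(y)$ gives a section $\exp_q\circ\,\Phi^*\circ\exp_y^{-1}$ of $\Phi$ over $\exp_y(B)$. Distinct sections have disjoint images. Lifting radial geodesics backwards shows that these images exhaust the preimage of $\exp_y(B)$. So this neighborhood is evenly covered, and the connectedness of $Z$ finishes the proof. ∎

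## 4. Functions of exponential type

Let $A_\lambda$ be the space of $f\in\mathcal O(X)$ with $|f|\le Ce^{\lambda u}$ for some $C$. Put $A=\bigcup_\lambda A_\lambda$, and let $K$ be the field of fractions of $A$. We write $\|f\|=\max_M|f|$.

**Proposition 4.1.** *Let $f\in\mathcal O(X)$.*

(a) *If $f\circ P_v$ has exponential type at most $\lambda$ for a dense set of $v$, then $|f|\le\|f\|e^{\lambda u}$.*

(b) *If $\int_X|f|e^{-\lambda u}\omega^n<\infty$, then $f\in A_\lambda$.*

(c) *If $f\in K$, then $f\in A$.*

*Moreover $\Gamma(A_\lambda,A_\mu)\subset A_{\lambda+\mu}$, and $\dim A_\lambda\le C(1+\lambda)^n$.*

*Proof.* Since $|f\circ P_v|\le\|f\|$ on the real axis, (a) follows from the Phragmén–Lindelöf theorem and continuity.

For (b), we use the invariance of $dv$ under the geodesic flow. It shows that for almost every $v$ the function $|f\circ P_v|e^{-\lambda|s|}(1+t^2)^{-1}$ is integrable on $\{|s|\ge1\}$. The mean value inequality then shows that $f\circ P_v$ has type at most $\lambda$, and (a) applies.

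For (c), write $f=f'/f''$ with $f',f''\in A_\lambda$. For a dense set of $v$, the entire function $f\circ P_v$ is a quotient of functions of type at most $\lambda$. Its Nevanlinna characteristic is at most $C\lambda r+O(1)$, with $C$ absolute. Its type is therefore bounded independently of $v$, and (a) applies again.

Put $\psi=\sqrt{1+u^2}$. This function is strictly plurisubharmonic, with bounded gradient and Laplacian. For $f\in A_\lambda$, integrate $\Delta|f|^2$ against $e^{-2(\lambda+\epsilon)\psi}$ times a cutoff function of $u$. This gives $\int|df|^2e^{-2(\lambda+\epsilon)u}\omega^n<\infty$. The assertion about $\Gamma$ follows from Proposition 2.1, (b) and (a).

Finally, cover $M$ by finitely many coordinate balls whose concentric dilates by the factor $e$ lie in $\{u\le1\}$. If $f\in A_\lambda$ vanishes to order $k$ at all the centers, then the Schwarz lemma gives $\|f\|\le e^{\lambda-k}\|f\|$. So $f=0$ when $k>\lambda$, and the dimension bound follows. ∎

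Let $\mathcal R$ be the space of holomorphic $n$-forms $\alpha$ such that $\int|\alpha|^2e^{-\mu\psi}\omega^n<\infty$ for some $\mu$. Hörmander's theorem for $n$-forms requires no curvature hypothesis. Applied with the weight $\mu\psi$ plus cut-off logarithmic poles, it shows that $\mathcal R$ realizes arbitrary jets at any finite set of points.

By Proposition 4.1(b), $\delta\alpha\beta\in A$ for $\alpha,\beta\in\mathcal R$. Hence $A$ separates the points of $M$ and provides local coordinates at each of them. Also $\alpha/\beta\in K$ for $\beta\neq0$, so $K$ separates the points of $X$.

Choose $f_1,\dots,f_n\in A$ which are coordinates at a point of $M$. Any $f\in A$ is algebraic over $\mathbf C(f_1,\dots,f_n)$, of degree bounded independently of $f$. Indeed, fix $d$ large, and count the monomials $f^jf_1^{k_1}\cdots f_n^{k_n}$ with $j\le d$ and $|k|\le N$. As $N\to\infty$, there are too many of them for the dimension bound. By the primitive element theorem, $K$ is finitely generated.

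Complete the $f_j$ to a system $F=(f_1,\dots,f_N)$ in $A$ which generates $K$. Let $Y\subset\mathbf C^N$ be the Zariski closure of $F(X)$, so that $\mathbf C(Y)=K$. Choose a nonempty smooth affine open subset $Y^\circ\subset Y$ on which:

- the first $n$ coordinates are étale;
- the matrix $(\Gamma(f_j,f_k))_{j,k\le n}$ is regular and invertible.

Put $X^\circ=F^{-1}(Y^\circ)$.

**Proposition 4.2.** *The map $F\colon X^\circ\to Y^\circ$ is biholomorphic.*

*Proof.* The matrix $\Gamma(f_j,f_k)$ defines a nondegenerate dual metric on $Y^\circ$. Its invertibility makes $df_1,\dots,df_n$ independent on $X^\circ$. By Proposition 3.1, $F$ is a covering of $Y^\circ$. There is only one sheet, because $K=\mathbf C(Y)$ separates points. ∎

We will also need estimates on the complexified tangent spaces of $M$. Let $f\in A_\lambda$ and $x\in M$, and expand $f\circ\exp_x=\sum f^{[k]}$ in homogeneous polynomials. Bernstein's inequality along the geodesics through $x$ gives $|f^{[k]}|\le\|f\|\lambda^k/k!$ on the real unit sphere. By polarization, $f\circ\exp_x$ has exponential type on $\mathbf C^n$.

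Euler's identity and Bernstein's inequality for trigonometric polynomials bound the first derivatives of $f^{[k]}$ on the real unit sphere by $2k\|f\|\lambda^k/k!$. With (3.1), this gives
$$|df(\eta_j(z))|\le 2\lambda\|f\|\,|z|\,e^{\lambda|z|}. \tag{4.1}$$

## 5. Proof of Theorem 3

Let $\bar Y$ be a smooth projective compactification of $Y^\circ$.

**Proposition 5.1.** *The variety $\bar Y$ is rationally connected. In particular $H^1(\bar Y;\mathbf Z)=0$.*

*Proof.* The map $F\circ\exp_x$ defines a nondegenerate meromorphic map $\mathbf C^n\dashrightarrow\bar Y$. Its components are quotients of functions of exponential type, so it has order at most $1$. Campana and Winkelmann [CW] proved that a compact Kähler $n$-fold is rationally connected if it admits a nondegenerate meromorphic map from $\mathbf C^n$ of order less than $2$. ∎

An isometry of $M$ acts holomorphically on $X$ and preserves $u$, so it acts on $K$. This action is faithful, since $A$ separates the points of $M$. Thus the isometry group embeds in the group of birational transformations of $\bar Y$.

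Prokhorov–Shramov [PS], together with Birkar's boundedness theorem [B], proved the following. There is a constant $J_n$ such that every finite group of birational transformations of a rationally connected $n$-fold has an abelian subgroup of index at most $J_n$. This proves the assertion about isometries.

By the Cheeger–Gromoll theorem [CG], $\Pi=\pi_1(M)$ has a normal subgroup $\Pi_0\cong\mathbf Z^k$ of finite index. For each $m\geq 1$, the finite group $\Pi/m\Pi_0$ acts faithfully by isometries on a closed covering of $M$. That covering also has an entire tube. Hence $\Pi$ has a subgroup of index at most $J_n$ whose commutator subgroup lies in $m\Pi_0$.

There are only finitely many subgroups of index at most $J_n$, so one of them works for infinitely many $m$. That subgroup is abelian. ∎

## 6. Holomorphic extension of a volume form

From now on $M$ is simply connected and oriented.

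**Proposition 6.1.** *There is a nowhere vanishing holomorphic $n$-form $\Omega$ on $X$ with $\delta\Omega^2\in A$.*

*Proof.* The bundle $K_X$ restricts to $\Lambda^nT^*M\otimes\mathbf C$ on $M$, so it has a nowhere vanishing smooth section $\Theta$. Write
$$\alpha=df_1\wedge\dots\wedge df_n=\phi\,\Theta .$$
The function $\phi$ has no zeros on $X^\circ\cong Y^\circ$, so it defines a class in $H^1(Y^\circ;\mathbf Z)$.

The residues of this class along $\bar Y\setminus Y^\circ$ form a homologically trivial divisor. By Proposition 5.1 this divisor is principal, and the class is determined by its residues. So the class is represented by an invertible regular function $w$ on $Y^\circ$.

Regard $w$ as an element of $K$, and put $\Omega=\alpha/w$. This meromorphic form has neither zeros nor poles on $X^\circ$. Its order along a component of $X\setminus X^\circ$ is the winding number of $\phi/w$ around that component, which is zero. So $\Omega$ is holomorphic and nowhere vanishing.

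Finally, $\delta\Omega^2=\det(\Gamma(f_j,f_k))/w^2$ is holomorphic and lies in $K$. Apply Proposition 4.1(c). ∎

Write $\Omega|_M=\rho\,\mathrm{vol}$. Along the leaf $P_v$, put $a(z)=\Omega(\xi_1,\dots,\xi_n)$. This is an entire function whose zeros are the focal times.

**Proposition 6.2.** *After multiplying $\Omega$ by a constant we have $\rho>0$, and for every $v\in SM$*
$$\operatorname{Hess}\log\rho\,(v,v)=\operatorname{Ric}(v,v)-\sum_jt_j^{-2}, \tag{6.1}$$
$$|a(is)|=|a(0)|\prod_j\big(1+s^2/t_j^2\big)^{1/2}. \tag{6.2}$$

*Proof.* By (2.2),
$$a^2\det h'=(\delta\Omega^2)\circ P_v ,$$
and the right side has exponential type. We estimate the Nevanlinna characteristic of $\det h'$.

Its poles have order at most twice the order of the corresponding zeros of $a$. By Sturm comparison, there are $O(r)$ of these zeros in $[-r,r]$. Harnack's inequality and (2.1) give $\|h'\|\le C(1+|z|^2)/s^2$, so the proximity function is $O(\log r)$. Thus $T(r,\det h')=O(r)$, and therefore $T(r,a)=O(r)$.

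Hadamard's theorem now gives
$$a(z)=a(0)e^{cz}\prod_j(1-z/t_j)e^{z/t_j}.$$
For real $t$, on the other hand,
$$a(t)=\rho(\gamma(t))\Big(1-\tfrac12\operatorname{Ric}(v,v)t^2+O(t^3)\Big).$$
Comparing $(\log a)''(0)$ in the two formulas gives (6.1).

The right side of (6.1) is real. So $\arg\rho$, which is globally defined, has zero Hessian and is constant. We normalize it to be zero. Then $c$ is real, and (6.2) follows. ∎

**Corollary 6.3.** *If the sectional curvature lies in $[1,1+\varepsilon]$, then $|\operatorname{Hess}\log\rho|\le(n-1)\varepsilon$, and for $s>0$*
$$\frac{d}{ds}\log|a(is)|\ge(n-1)\tanh s. \tag{6.3}$$

*Proof.* On the unit sphere the focal times are the zeros $\tau_j$ of $\cos^{n-1}t$, and $\sum\tau_j^{-2}=n-1$. By the Morse index theorem and comparison of index forms,
$$(1+\varepsilon)^{-1/2}|\tau_j|\le|t_j|\le|\tau_j| ,$$
where the positive and the negative zeros are ordered separately. Both terms on the right of (6.1) therefore lie in $[n-1,(n-1)(1+\varepsilon)]$. By (6.2), the left side of (6.3) equals
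$$\sum_j\frac{s}{s^2+t_j^2}\ \ge\ \sum_j\frac{s}{s^2+\tau_j^2}=(n-1)\tanh s .\qquad ∎$$

## 7. Growth estimate for eigenfunctions

In holomorphic coordinates with $\Omega=dz_1\wedge\dots\wedge dz_n$, define
$$L=\sum\partial_j\,G^{jk}\partial_k .$$
This is a holomorphic differential operator on all of $X$. On $M$ it restricts to $\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot\,)$, which is elliptic and self-adjoint in $L^2(\rho\,\mathrm{vol})$. We also apply $L$ to functions which are not holomorphic, using the same formula.

**Proposition 7.1.** *At the point $P_v(is)$, with $s>0$,*
$$-2\operatorname{Re}Lu\ \ge\ \frac{d}{ds}\log|a(is)|-\frac{n-1}{2s}.$$

*Proof.* By (2.3), $2iLu=\operatorname{div}_\Omega V$, where $V=(P_v)_*\partial_z$ is the $(1,0)$-field tangent to the leaves. Parametrize nearby leaves by a transversal to the geodesic flow in $SM$ which is tangent at $v$ to the contact distribution. The coordinate fields of this parametrization commute with $V$. Along our leaf they span the real fields induced by the normal Jacobi fields.

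Put $z_0=is$, and let $h_\perp$ be the upper left block of $h$ of size $n-1$. For $j<n$, form the complex combination $\zeta_j$ of these coordinate fields which corresponds to
$$\eta_j-\sum_{k<n}\overline{h_{kj}(z_0)}\,\xi_k .$$
Each $\zeta_j$ commutes with $V$ and has type $(1,0)$ at $z_0$. Along the leaf,
$$\Omega(\zeta_1,\dots,\zeta_{n-1},V)=a(z)\det\big(h_\perp(z)-\overline{h_\perp(z_0)}\big).$$
The $(n,0)$-part of the Lie derivative of $\Omega$ along $V$ is $(\operatorname{div}_\Omega V)\,\Omega$. Differentiating at $z_0$ therefore gives
$$\operatorname{div}_\Omega V=\frac{a'}{a}+\frac1{2i}\operatorname{tr}\big((\operatorname{Im}h_\perp)^{-1}h_\perp'\big).$$
By (2.1), the trace has modulus at most $(n-1)/s$. The result follows. ∎

**Proposition 7.2.** *Suppose the sectional curvature is at least $1$, and let $Lf=-Ef$ on $M$. Then $f$ extends to an element of $A_d$, where $d\ge0$ satisfies $d(d+n-1)\le E$.*

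*Proof.* By analytic elliptic regularity, $f$ extends to a neighborhood of $M$. The level sets of $u$ are non-characteristic for $L$, because $G(\partial u,\partial u)=-\frac14$. By Zerner's theorem [H, Theorem 9.4.7], a holomorphic solution of a holomorphic linear equation continues across a non-characteristic boundary. So $f$ extends to all of $X$.

Put $m(s)=\max_{u=s}\log|f|$. This function is non-decreasing, and it is convex by the three lines theorem on the leaves. Let $s>0$ be a point where $m$ is twice differentiable. Choose a quadratic polynomial $\chi$ which touches $m$ from above at $s$. Then $W=\log|f|-\chi(u)$ has a local maximum at some point $q$ of $\{u=s\}$.

By Proposition 2.1 and Takagi's factorization, there is a unitary frame at $q$ in which $G$ is diagonal, with entries in $[0,1]$. At a local maximum we have $|W_{jj}|\le-W_{j\bar j}$. Since $\sum(u^2)_{j\bar j}=n/2$ and $|\partial u|^2=\frac14$, it follows that
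$$\operatorname{Re}LW\le-\sum_jW_{j\bar j}=\frac{\chi''}4+\frac{(n-1)\chi'}{4s}. \tag{7.1}$$

At $q$ we also have $\partial\log f=2\chi'\partial u=-i\chi'p$. Hence $L\log f=-E+\chi'^2$, and
$$LW=\frac{\chi'^2-E}{2}+\frac{\chi''}{4}-\chi'Lu .$$
Substitute this in (7.1); the terms in $\chi''$ cancel. Now use Proposition 7.1 and (6.3), whose proof needed only the lower curvature bound. We obtain
$$m'(s)^2+(n-1)\Big(\tanh s-\frac1s\Big)m'(s)\le E$$
for almost every $s$. So $d=\lim_{s\to\infty}m'(s)$ is finite and satisfies the stated inequality. ∎

The estimate is an equality for spherical harmonics on the round sphere.

## 8. Proof of Theorem 1

Suppose that the simply connected case fails. Take counterexamples $(M_k,g_k)$ with sectional curvature in $[1,1+1/k]$. By Klingenberg's injectivity radius estimate and the Cheeger–Gromov compactness theorem (see [P]), we may pass to a subsequence with $M_k=S^n$ and $g_k$ converging to the round metric in $C^{1,\alpha}$. Then geodesics with convergent initial data converge to great circles. By Corollary 6.3, we may normalize the weights so that $\rho_k\to1$ uniformly.

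We will show that the conclusions hold for large $k$. We usually omit the index $k$.

### 8.1. The functions of low type

Let $\mathcal P_\ell$ be the space of restrictions to $S^n$ of polynomials of degree at most $\ell$.

**Proposition 8.1.** *For fixed $\ell$ and large $k$, we have $\dim A_{\ell+1/2}\le\dim\mathcal P_\ell$. A sequence $f_k\in A_{\ell+1/2}(g_k)$ which is bounded in $L^2(M)$ has a subsequence converging uniformly on $M$ to an element of $\mathcal P_\ell$.*

*Proof.* By Bernstein's inequality, $f_k$ is Lipschitz on $M$ with constant $(\ell+\frac12)\|f_k\|$. So $\|f_k\|$ is controlled by the $L^2$ norm, and a subsequence converges uniformly.

By Montel's theorem, the limit has exponential type at most $\ell+\frac12$ on every great circle. Its restriction to each great circle is therefore a trigonometric polynomial of degree at most $\ell$. The continuous functions with this property form a closed rotation-invariant space, which does not contain $(x_1+ix_2)^j$ for $j>\ell$. So that space is $\mathcal P_\ell$.

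Applying this to orthonormal systems gives the dimension bound. ∎

By the min-max principle, the eigenvalues of $L$ converge to those of the round Laplacian, and the corresponding spectral subspaces converge in $L^2$. In particular, $n+1$ eigenvalues of $-L$ tend to $n$. Propositions 7.2 and 8.1 now give functions
$$f_1,\dots,f_{n+1}\in A_\lambda,\qquad 1\le\lambda=\lambda_k\to1,$$
which are real on $M$ and converge uniformly there to $x_1,\dots,x_{n+1}$. For large $k$, the functions $1,f_1,\dots,f_{n+1}$ form a basis of $A_{3/2}$.

Polynomials of degree at most $2$ in the $f_j$ belong to $A_{5/2}$. The space of such polynomials in $n+1$ variables has dimension $1+\dim\mathcal P_2$. By Proposition 8.1, the $f_j$ satisfy a nontrivial real relation of degree at most $2$.

Any limit of normalized relations vanishes on $S^n$, and so is a multiple of $\sum x_j^2-1$. Hence for large $k$ the relation is unique up to scale, and *every* element of $A_{5/2}$ is a polynomial of degree at most $2$ in the $f_j$. After a real affine change of the $f_j$, tending to the identity, the relation becomes $\sum f_j^2=1$.

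We obtain a holomorphic map
$$\Phi=(f_1,\dots,f_{n+1})\colon X\to\mathcal Q$$
which intertwines the involution with conjugation. Its restriction $M\to S^n$ is uniformly close to the identity, and hence is onto. In particular $\Phi(X)$ is Zariski dense in $\mathcal Q$.

### 8.2. The Jacobian

Let $\Omega_{\mathcal Q}$ be the standard volume form of $\mathcal Q$, and write $\Phi^*\Omega_{\mathcal Q}=J\,\Omega$. Then
$$f_jJ\,\Omega=\pm\,df_1\wedge\dots\wedge\widehat{df_j}\wedge\dots\wedge df_{n+1}. \tag{8.1}$$
It follows that $(f_jJ)^2\,\delta\Omega^2$ is a minor of the matrix $(\Gamma(f_l,f_m))$. By Proposition 4.1(c), $f_jJ\in A$.

Evaluate (8.1) on $\eta_1,\dots,\eta_n$ at $z=is$, with $s\ge1$. By (4.1), the right side is $O(s^ne^{n\lambda s})$. On the left we have
$$\Omega(\eta_1,\dots,\eta_n)=a\det h .$$
By (6.3), $|a(is)|\ge c\,e^{(n-1)s}$. By Harnack's inequality, $|\det h(is)|\ge\det Y(is)\ge c\,s^{-n}$. Therefore
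$$|(f_jJ)(P_v(is))|\le C_v\,s^{2n}e^{(n\lambda-n+1)s},$$
and the same estimate holds for $-v$.

A function of exponential type which is bounded on the real axis has its type determined by its growth on the imaginary axis. So Proposition 4.1(a) gives $f_jJ\in A_{3/2}$ for large $k$.

Thus $J=\sum f_j(f_jJ)$ is the pullback of a regular function $J_0$ on $\mathcal Q$, and each $x_jJ_0$ has degree at most $1$. Degrees add in $\mathbf C[\mathcal Q]$, because $\sum x_j^2$ is irreducible for $n\ge2$. So $J_0$ is constant. It is nonzero since $\Phi(M)=S^n$. Hence $\Phi$ is a local biholomorphism.

### 8.3. The metric

By Proposition 4.1, $\Gamma(f_j,f_l)\in A_{5/2}$. So $G$ descends to a bivector
$$G_{\mathcal Q}=\sum\Gamma_{jl}(x)\,\partial_j\otimes\partial_l$$
on $\mathcal Q$. Here the $\Gamma_{jl}$ are real polynomials of degree at most $2$, and $\sum_lx_l\Gamma_{jl}=0$ on $\mathcal Q$.

Use $\sum x_j^2=1$ to write each $\Gamma_{jl}$ as the sum of a linear form and a quadratic form. The two parts satisfy the last relation separately, by parity, and identically, by homogeneity.

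The linear part is a $3$-tensor which is symmetric in one pair of indices and skew in another, so it vanishes. The quadratic part defines a form $\sum\Gamma_{jl}(x)p_jp_l$ of bidegree $(2,2)$ which is invariant under $p\mapsto p+tx$. Such a form is invariant under $SL_2$ acting on the pair $(x,p)$. By the first fundamental theorem of invariant theory, it is a quadratic form $R(x\wedge p)$. This will give (b) once (a) is proved.

### 8.4. Bijectivity

Let $H\subset\mathcal Q$ be the locus where $G_{\mathcal Q}$ is degenerate. It is a hypersurface or is empty. By Proposition 3.1, $\Phi$ is a covering over $\mathcal Q\setminus H$, with $\nu\geq1$ sheets.

Put $\psi_0=\frac12\log(1+\|x\|^2)$. Then $\psi_0\circ\Phi\le\lambda u+C$, and so
$$\nu\int_{\mathcal Q}(dd^c\psi_0)^n=\int_X\big(dd^c(\psi_0\circ\Phi)\big)^n\le\lambda^n\int_X(dd^cu)^n. \tag{8.2}$$
The inequality is the usual comparison of Monge–Ampère masses. It follows by applying Stokes' theorem to $\max(\psi_0\circ\Phi+C',(\lambda+\epsilon)u)$ and letting $C'\to\infty$.

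The last integral in (8.2) is the contact volume of $SM$, so it equals $c_n\operatorname{vol}(M)$ for a dimensional constant $c_n$. For the round sphere $u-\psi_0$ is bounded on $\mathcal Q$. The same comparison then gives $\int_{\mathcal Q}(dd^c\psi_0)^n=c_n\operatorname{vol}(S^n)$. Therefore
$$\nu\le\lambda^n\,\frac{\operatorname{vol}(M)}{\operatorname{vol}(S^n)}<2$$
for large $k$. So $\nu=1$, and the local biholomorphism $\Phi$ is injective.

The set $Z=\mathcal Q\setminus\Phi(X)$ is a closed subset of $H$ with Stein complement. Let $H'$ be the union of the irreducible components of $H$ contained in $Z$. A holomorphic function on $\mathcal Q\setminus Z$ extends across the other components, by Thullen's theorem and the second Riemann extension theorem. As $\mathcal Q\setminus Z$ is Stein, this forces $Z=H'$.

If $H'$ were nonempty, then $H_2(\mathcal Q,\mathcal Q\setminus H')$ would be nonzero. But $\Phi$ is a homotopy equivalence, since it maps $M$ diffeomorphically onto $S^n$. Hence $Z$ is empty, and $\Phi$ is biholomorphic.

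The regular functions on $\mathcal Q$ pull back to elements of $A$. Conversely, $K$ has transcendence degree $n$, so an element of $A$ is a holomorphic function on $\mathcal Q$ which is algebraic over $\mathbf C(\mathcal Q)$. Such a function is regular. This proves (a) and (b) for large $k$, contradicting the choice of the $M_k$.

The argument shows also that $\varepsilon_n$ can be chosen so that $A_{3/2}$ is spanned by $1,f_1,\dots,f_{n+1}$. For a manifold which is not simply connected, apply this to the universal cover, which is compact. The deck group preserves $A_{3/2}$, so it acts by real affine maps preserving $S^n$. It is therefore a finite subgroup of $O(n+1)$. The proof of Theorem 1 is complete. ∎

## 9. Open questions

The main question left open is whether Theorem 1(a) holds for every entire metric on $S^3$. Pinching was used to produce $n+1$ functions of type close to $1$, and to bound the number of functions of type close to $2$. For large Cheeger deformations the coordinate functions have very different types, so another mechanism is needed.

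Complex projective space has an entire tube and sectional curvature in $[1,4]$. So the best constant satisfies $\varepsilon_n<3$ for even $n\ge4$. It is natural to ask whether strict quarter pinching suffices.

Finally, Theorem 1(b) reduces the classification of pinched entire metrics to a problem about finitely many coefficients. Which quadratic forms $R$ occur? Theorem 2 gives a strong necessary condition: the Euler equations of $R$ can have no movable singularities along complex geodesics.
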